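\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\dd}{\,\mathrm{d}}
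\newcommand{\sd}{\operatorname{sd}}

\begin{document}

\title[Non-equilibrium fluctuations in every dimension]{Gaussian fluctuations out of equilibrium for gradient exclusion processes with arbitrary speed change in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Exclusion with speed change, non-equilibrium fluctuations, Boltzmann--Gibbs principle, weighted empirical processes, local entropy production}

\begin{abstract}
We study exclusion processes with speed change on the $d$-dimensional discrete torus of side $N$, started from a smooth local equilibrium. The rates are positive, of finite range, of gradient type and reversible for the Bernoulli measures. They are otherwise arbitrary: no attractiveness, duality or smallness is assumed. We prove that, for every $d\geq1$, the empirical density, centered at its mean and multiplied by $N^{d/2}$, converges in the Skorokhod topology to the Ornstein--Uhlenbeck process predicted by fluctuating hydrodynamics. For this class of models a central limit theorem was known only for $d\leq 3$. From dimension four on, a deterministic error competes with the noise. We separate the two by a finite expansion in weighted many-particle fluctuation fields, which resemble the two-particle process of Lu\c con and Stannat.

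2020 \textit{Mathematics Subject Classification: 60K35, 60F17, 60H15, 82C22.}
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the central limit theorem for the density of a conservative lattice gas away from equilibrium. Particles live on $\bbT_N:=(\bbZ/N\bbZ)^d$, with at most one per site, and the configuration $\eta_t\in\{0,1\}^{\bbT_N}$ has generator
\begin{equation}\label{eq:gen}
LF=\sum_b c_b\,\nabla_bF,\qquad \nabla_bF(\eta):=F(\eta^b)-F(\eta).
\end{equation}
The sum runs over the bonds $b=\{x,x+e_i\}$, and $\eta^b$ is obtained from $\eta$ by exchanging the contents of the two ends of $b$. The rate $c_b=\tau_xc_i$ is the translate by $x$ of a local function $c_i$, so that the speed of a particle depends on its surroundings. The hypotheses on the rates are listed in Section~\ref{sec:assumptions}.

\subsection{Lattice gases out of equilibrium}
\subsubsection{Empirical measure and hydrodynamic limit}
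For a local function $g$, let $\tilde g(\rho)$ be its mean under the Bernoulli product measure of density $\rho$. Set $D_i:=\tilde c_i$ and $\chi(\rho):=\rho(1-\rho)$. Fix $T>0$. It is classical \cite{KL,Spohn} that the empirical measure
\[
\pi^N_t:=N^{-d}\sum_{x\in\bbT_N}\eta_{tN^2}(x)\,\delta_{x/N},\qquad t\in[0,T],
\]
converges to $u_t(x)\dd x$, where $u$ solves on $\bbT^d:=(\bbR/\bbZ)^d$ the nonlinear diffusion equation
\begin{equation}\label{eq:hydro}
\partial_tu=\sum_{i=1}^d\partial_i\big(D_i(u)\,\partial_iu\big).
\end{equation}

\subsubsection{Fluctuations around the mean}
\begin{definition}
The fluctuation process is $Y^N_t:=N^{d/2}\big(\pi^N_t-\bE\pi^N_t\big)$, $t\in[0,T]$.
\end{definition}
Fluctuating hydrodynamics predicts that $Y^N$ converges to the solution of
\begin{equation}\label{eq:spde}
\partial_tY=\sum_i\partial_i^2\big(D_i(u)Y\big)+\sum_i\partial_i\Big(\sqrt{2\chi(u)D_i(u)}\;\dot B_i\Big),
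\end{equation}
where the $\dot B_i$ are independent space-time white noises. Our main result, Theorem~\ref{th:clt}, proves this in every dimension.

The choice of centering matters. The difference $\pi^N_t-u_t$ is the sum of the random term $N^{-d/2}Y^N_t$ and the deterministic term $\bE\pi^N_t-u_t$. Take for instance $c_i\equiv1$ and $u_0(x)=\frac12+\frac14\cos 2\pi x_1$. The cosine mode of $\bE\pi^N_t$ decays at rate $4N^2\sin^2(\pi/N)$, and that of $u_t$ at rate $4\pi^2$. The deterministic term is thus of order exactly $N^{-2}$. It is negligible against the noise for $d\leq3$, comparable to it for $d=4$, and dominant for $d\geq5$.

This is the difficulty of high dimensions. Comparing the law of $\eta_t$ with a product measure bounds the deterministic and the random errors together, and gives at best the precision $N^{-2}$. One has to show that everything between the sizes $N^{-2}$ and $N^{-d/2}$ is deterministic.

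\subsubsection{Existing literature}
In equilibrium, \eqref{eq:spde} follows from the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}. The extension to non-equilibrium states is a long-standing problem: see \cite[Conjecture~II.3.6]{Spohn}, \cite[Chapter~11]{KL} and the introduction of \cite{JM}. Early results rest on duality or on correlation estimates for special models \cite{DP,FPV}. Chang and Yau \cite{CY} solved the one-dimensional Ginzburg--Landau model. Jara and Menezes \cite{JM} sharpened the relative entropy method and treated the weakly asymmetric simple exclusion process for $d\leq3$.

The closest result is that of Landim and Sethuraman \cite{LaSe}. They prove the central limit theorem for a general class of gradient exclusion processes when $d\leq3$, in the topology of $L^1(0,T;H^{-p})$. They point out that their bound on the entropy production is too weak to give the Boltzmann--Gibbs principle when $d\geq4$. We remove the restriction on $d$ and obtain convergence in the Skorokhod space. On the other hand, the initial laws allowed in \cite{LaSe} are more general than ours.

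\subsubsection{The method}
Lu\c con and Stannat \cite{LuSt} met a competition of the same kind for mean-field diffusions coupled through a weight $|x-y|^{-\alpha}$. Their idea is to treat the term that prevents the fluctuation equation from closing as a new process, a weighted two-particle sum with its own semimartingale decomposition. The singularity is carried by the weight, and the test functions stay smooth. The diagonal then produces a deterministic term, which overtakes the noise when $\alpha>\frac12$.

A similar weighted sum appears in our analysis of \eqref{eq:gen}. In our setting the two-particle process does not close, so our construction has to be iterated. Each iteration produces a deterministic term, a small noise, and a new weighted field with more particles whose weight is smaller by a power of $N$. Finitely many iterations suffice. They are made possible by two estimates, which we believe to be new. The first replaces a local observable, up to any power of $N$, by polynomials of bounded degree in smooth averages of the density (Lemma~\ref{lem:replace}). The second is a form of local equilibrium that fails with probability less than any power of $N$ (Proposition~\ref{prop:apriori}).

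Several tools come from elsewhere. The diffusive bound on the entropy flux through the boundary of a box goes back to Fritz \cite{Fritz}, and its $L^2$ form to Janvresse, Landim, Quastel and Yau \cite{JLQY}. Averaged conditional expectations are used as cutoffs in \cite{GGM}. The iteration over dyadic scales is modelled on \cite{AL}. The hierarchy of fields is in the spirit of the $v$-functions of \cite{DP} and of the second-order Boltzmann--Gibbs principle of \cite{GJ}. We prove the versions that we need.

\subsubsection{Comments and perspective}
The deterministic terms are discarded, not computed, and we do not determine the asymptotics of $\bE\pi^N_t-u_t$. The exponent $\kappa$ of Theorem~\ref{th:BG} is not meant to be sharp. The gradient condition puts two derivatives on the test function in \eqref{eq:drift}. This is used in an essential way, and non-gradient models are not covered.

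\subsubsection{Outline of the paper}
Section~\ref{sec:main} introduces the many-particle fields and states the results. Section~\ref{sec:tight} derives the Boltzmann--Gibbs principle and tightness from three propositions. The limit is identified in Section~\ref{sec:conv}, and the three propositions are proved in Section~\ref{sec:proofs}.

\section{Main results}\label{sec:main}
Constants $C,c>0$ may depend on the model, on $u_0$, on $T$, and on fixed parameters such as degrees and exponents. They never depend on $N$, nor on times, positions, scales or test functions. Throughout, $N$ is large in terms of the fixed parameters. We write $A\lesssim B$ for $A\leq(\log N)^CB$. We denote the standard deviation by $\sd$, the sup-distance on the torus by $|x-y|$, and the filtration of the process by $(\cF_t)$.

\subsection{Assumptions}\label{sec:assumptions}
\begin{enumerate}
\item[(A1)] Each $c_i$ is a strictly positive local function that depends neither on $\eta(0)$ nor on $\eta(e_i)$.
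\item[(A2)] There are local functions $h_{il}$ such that
\begin{equation}\label{eq:grad}
c_i(\eta)\big(\eta(0)-\eta(e_i)\big)=\sum_{l=1}^d\big(h_{il}-\tau_{e_l}h_{il}\big).
\end{equation}
\item[(A3)] The profile $u_0:\bbT^d\to(0,1)$ is smooth, and the $\eta_0(x)$ are independent with means $u_0(x/N)$.
\end{enumerate}
Assumption (A1) makes the Bernoulli measures reversible, and (A2) is the gradient condition. An example is $c_i=1+\beta(\eta(-e_i)+\eta(2e_i))$, for any $\beta>-\frac12$. Equation \eqref{eq:hydro} has a smooth solution with values in $[\min u_0,\max u_0]$, see \cite{LSU}.

\subsection{Decomposition of the fluctuation process}
Times attached to $u$, $\pi^N$ and $Y^N$ lie in $[0,T]$. We otherwise use microscopic variables $t\in[0,TN^2]$ and $x\in(\bbR/N\bbZ)^d$. Let $\rho_t(x):=u_{t/N^2}(x/N)$, and let $\nu_t$ be the product measure with means $\rho_t(x)$, $x\in\bbT_N$. For a test function $\varphi$ and a local function $g$, set
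\begin{gather*}
X_t(\varphi):=\sum_{x\in\bbT_N}\varphi(x)\big(\eta(x)-\rho_t(x)\big),\qquad \bar g_{t,x}:=\tau_xg-\tilde g(\rho_t(x)),\\
W^g_{t,x}:=\bar g_{t,x}-\tilde g'(\rho_t(x))\big(\eta(x)-\rho_t(x)\big).
\end{gather*}
These are functions of $\eta$. As random variables they are evaluated at $\eta_t$.

\subsubsection{Semimartingale representation}
Let $\cL_s:=\sum_iD_i(\rho_s)\partial_i^2$, and let $\mathrm d_i^+$, $\mathrm d_i^-$ be the forward and backward lattice differences.
\begin{proposition}\label{prop:drift}
For every smooth function $(s,x)\mapsto\varphi_s(x)$,
\begin{equation}\label{eq:drift}
\begin{split}
(\partial_s+L)X_s(\varphi_s)={}&X_s(\partial_s\varphi_s+\cL_s\varphi_s)+\sum_{x,i,l}\mathrm d_l^-\mathrm d_i^+\varphi_s(x)\,W^{h_{il}}_{s,x}\\
&+\sum_iX_s\big(D_i(\rho_s)(\mathrm d_i^-\mathrm d_i^+-\partial_i^2)\varphi_s\big)+\mathsf e_s,
\end{split}
\end{equation}
where $\mathsf e_s$ is deterministic and $|\mathsf e_s|\leq CN^{-4}\sum_x|\varphi_s(x)|$.
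\end{proposition}
\begin{proof}
Take the covariance of both sides of \eqref{eq:grad} with $\sum_xx_l\eta(x)$ under a Bernoulli measure. This gives $-\delta_{il}\chi D_i=-\chi\tilde h_{il}'$, that is, $\tilde h'_{il}=\delta_{il}D_i$. By \eqref{eq:grad} and summation by parts,
\[
LX_s(\varphi)=\sum_{x,i,l}\mathrm d_l^-\mathrm d_i^+\varphi(x)\,\tau_xh_{il}.
\]
Insert the definition of $W^{h_{il}}$ and use $\partial_s\rho_s=\sum_i\partial_i^2\tilde h_{ii}(\rho_s)$. One finds \eqref{eq:drift} with $\mathsf e_s=\sum_{x,i}\varphi_s(x)\,(\mathrm d_i^-\mathrm d_i^+-\partial_i^2)\tilde h_{ii}(\rho_s)(x)$.
\end{proof}

\subsubsection{Many-particle fluctuation fields}
Set
\begin{equation}\label{eq:scales}
\gamma:=\frac1{20(d+1)},\qquad n:=\lceil N^\gamma\rceil,\qquad R:=n^5,\qquad\text{so that}\quad R^{d+1}\leq CN^{1/4}.
\end{equation}
A \emph{scale} is an integer $r\in[n,R]$. Fix a finite family $\cG$ of local functions that contains $\eta(0)$, the $h_{il}$, and $c_i\,(\eta(0)-\eta(e_i))^j$ for $j=1,2$.

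\begin{definition}
An \emph{$r$-bump at $z\in\bbT_N$} is a smooth function $\theta$ supported in $\{|x-z|\leq2r\}$ such that $|\partial^j\theta|\leq r^{-d/2-|j|}$ for all multi-indices with $|j|\leq3$. A \emph{defect at $(t,z,r)$} is a function of the form
\[
\omega=\sum_{g\in\cG}\ \sum_{|x-z|\leq2r}\Big(\psi_g(x)\,W^g_{t,x}+r^{-1/2}\psi'_g(x)\,\bar g_{t,x}\Big),\qquad |\psi_g|,\,|\psi'_g|\leq r^{-d/2}.
\]
\end{definition}

\begin{definition}\label{def:field}
A \emph{term} $m$ of degree $k\geq1$ consists of a time $t\in[0,TN^2]$, a scale $r\leq n^2$, centers $z_1,\dots,z_k$ and functions $\xi_1,\dots,\xi_k$ of the configuration. It is \emph{regular} if $\xi_i=X_t(\theta_i)$ for every $i$, with $\theta_i$ an $r$-bump at $z_i$. It is \emph{defective} if this holds for $i\geq2$ and $\xi_1$ is a defect at $(t,z_1,r)$.

A \emph{weight} is a deterministic finite signed measure $w$ on terms. The associated \emph{field} is the random variable
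\[
\cH(w):=\int\langle m\rangle\,w(\mathrm dm),\qquad\langle m\rangle:=r^{-d/2}\prod_{i=1}^k\xi_i(\eta_t).
\]
With $I_q:=[qR,(q+1)R)$, we define
\[
\alpha_q:=\Big(\frac NR\Big)^d\sup_x|w|\Big\{m:\ t\in I_q,\ \min_i|z_i-x|\leq R\Big\},\qquad\|w\|:=\Big(\frac{N^2}R\Big)^{1/3}\|\alpha\|_{\ell^{3/2}}.
\]
\end{definition}
A weight is called regular or defective if it is carried by terms of that kind. Regular fields of degree two are the counterpart of the two-particle process of \cite{LuSt}. The norm $\|w\|$ requires each center to be spread out in space and time, but it allows any singularity in the relative positions of the centers. By H\"older's inequality, the total mass of $|w|$ is at most $C\|\alpha\|_{\ell^1}\leq C\|w\|$.

\subsection{Fluctuation results}
For $0\leq s\leq t\leq T$, let $f_s=S_{s,t}f$ be the solution on $\bbT^d$ of $\partial_sf_s+\cA_sf_s=0$, $f_t=f$, where $\cA_s:=\sum_iD_i(u_s)\partial_i^2$.

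\begin{theorem}\label{th:clt}
Let $d\geq1$ and $p>\frac d2+5$, and assume \textup{(A1)--(A3)}. Then $Y^N$ converges in law in the Skorokhod space $D([0,T],H^{-p}(\bbT^d))$ to the continuous centered Gaussian process $Y$ with covariance
\begin{equation}\label{eq:cov}
\begin{split}
\bE\big[Y_t(f)Y_{t'}(f')\big]={}&\int_{\bbT^d}\chi(u_0)\,S_{0,t}f\,S_{0,t'}f'\dd x\\
&+2\sum_i\int_0^{t\wedge t'}\!\!\int_{\bbT^d}\chi(u_s)D_i(u_s)\,\partial_iS_{s,t}f\;\partial_iS_{s,t'}f'\dd x\dd s.
\end{split}
\end{equation}
This is the solution of \eqref{eq:spde} started from an independent white noise of variance $\chi(u_0)$.
\end{theorem}

The main ingredient is a quantitative Boltzmann--Gibbs principle.

\begin{theorem}\label{th:BG}
Let $d\geq1$ and $\kappa:=\frac1{200(d+1)}$, and assume \textup{(A1)--(A3)}. For every local function $g$ there is a constant $C$ such that, for all bounded measurable $\psi:[0,T]\times\bbT_N\to\bbR$,
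\begin{equation}\label{eq:BG}
\sd\bigg(N^{-d/2}\int_0^T\sum_x\psi_t(x)\,W^g_{tN^2,x}\dd t\bigg)\leq CN^{-\kappa}\bigg(\int_0^T\|\psi_t\|_\infty^{3/2}\dd t\bigg)^{2/3}.
\end{equation}
The same bound holds with $N^{-1}\bar g$ in place of $W^g$.
\end{theorem}

\section{Tightness results}\label{sec:tight}
\subsection{First estimates}
\subsubsection{The backward flow}
For each scale $r$, fix a maximal $r$-separated set $\bbG_r\subset\bbT_N$ and a smooth partition of unity $(\zeta_y)_{y\in\bbG_r}$, with $\zeta_y$ supported in $\{|x-y|\leq2r\}$ and $|\partial^j\zeta_y|\leq Cr^{-|j|}$.

\begin{lemma}\label{lem:flow}
Let $\theta$ be an $r$-bump at $z$, and let $(\varphi_s)_{0\leq s\leq t}$ solve $\partial_s\varphi_s+\cL_s\varphi_s=0$, $\varphi_t=\theta$. Put $\ell:=(r^2+t-s)^{1/2}$ and $p_s(y):=(r/\ell)^de^{-|y-z|/\ell}$. Then $\sum_{y\in\bbG_r}p_s(y)\leq C$ and
\begin{equation}\label{eq:kernel}
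|\partial^j\varphi_s(x)|\leq Cr^{d/2}\ell^{-d-|j|}e^{-|x-z|/\ell},\qquad|j|\leq3.
\end{equation}
Moreover, there are $r$-bumps $\theta_{s,y}$ at $y$ and defects $\omega_{s,y}$ at $(s,y,r)$ such that
\begin{equation}\label{eq:split}
\varphi_s=C\sum_{y\in\bbG_r}p_s(y)\theta_{s,y},\qquad(\partial_s+L)X_s(\varphi_s)=\frac C{\ell^2}\sum_{y\in\bbG_r}p_s(y)\omega_{s,y}+\mathsf e_s,
\end{equation}
where $\mathsf e_s$ is deterministic and $|\mathsf e_s|\leq N^{-3}$.
\end{lemma}
\begin{proof}
In macroscopic variables the equation has fixed smooth coefficients. Over a time $v\leq T$, the space derivatives of order $j$ of its fundamental solution on $\bbR^d$ are bounded by $Cv^{-(d+|j|)/2}e^{-c|x-y|^2/v}$, and the same is true for parabolic systems with smooth bounded coefficients \cite[Chapter~9]{Friedman}. After periodization, this gives \eqref{eq:kernel} when $t-s\geq r^2$. When $t-s\leq r^2$, apply the bound without derivatives to the system solved by $(\partial^{j'}\varphi)_{|j'|\leq|j|}$, whose principal part is diagonal.

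To obtain \eqref{eq:split}, insert $1=\sum_y\zeta_y$ in $\varphi_s$ and in \eqref{eq:drift}. On the support of $\zeta_y$ one has $|\partial^j\varphi_s|\leq Cp_s(y)r^{-d/2}\ell^{-|j|}$. The third term on the right of \eqref{eq:drift} involves three derivatives, hence an extra factor $\ell^{-1}\leq r^{-1/2}$. Finally $\sum_x|\varphi_s(x)|\leq Cr^{d/2}=o(N)$.
\end{proof}

\subsubsection{Frozen reference measures}
Let $S_b$ consist of the two ends of $b$ and the sites on which $c_b$ depends. Let $a\geq1$ be an integer bounding its diameter. Given centers $\bz=(z_1,\dots,z_k)$, define
\[
\Lambda_j:=\Big\{x:\ \min_i|x-z_i|\leq aj\Big\},\qquad E_j:=\{b:\ S_b\subset\Lambda_j\}.
\]
Every bond that meets $\Lambda_j$ belongs to $E_{j+1}$. The connected components of $\Lambda_{R^2}$ have diameter at most $CR^2$, and we regard each of them as a subset of $\bbZ^d$.

The measure \emph{frozen at $(t,\bz)$} is the product measure $\nu$ on $\{0,1\}^{\Lambda_{R^2}}$ whose density $\bar\rho$ is constant on each component, equal to the value of $\rho_t$ at one of its points. By \eqref{eq:scales}, for $|s-t|\leq R^3$,
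\begin{equation}\label{eq:frozen}
|\rho_s-\bar\rho|\leq CR^2/N\quad\text{and}\quad\tfrac12\nu\leq\nu_s\leq2\nu\qquad\text{on }\Lambda_{R^2}.
\end{equation}
For a function $G$ of the configuration, $\|G\|$ is its norm in $L^2(\nu)$, and
\[
\cD_j(G):=\sum_{b\in E_j}\|\nabla_bG\|^2.
\]

We use two standard facts.
\begin{enumerate}
\item[(F1)] \emph{Logarithmic Sobolev inequality} \cite{Yau,CMR}. There is $C=C(d)$ such that, if $\mu$ is the uniform measure on the configurations with a given number of particles in a cube $B$ of side $l$, then
\[
\mathrm{Ent}_\mu(G^2)\leq Cl^2\sum_{b\subset B}\mu[(\nabla_bG)^2].
\]
The same bound follows for $\mathrm{Var}_\mu(G)$, and both inequalities tensorize over disjoint cubes.
\item[(F2)] \emph{Finite speed of propagation.} Construct the process from independent marked Poisson clocks on the bonds. Information travels only along sequences of successive rings whose sets $S_b$ intersect consecutively. The probability that a given time interval of length $s$ contains such a sequence with $j$ rings is at most $CN^d(Cs)^j/j!$.
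\end{enumerate}

The next lemma is a quantitative one-block estimate.

\begin{lemma}\label{lem:defect}
Let $\nu$ be frozen at $(t,\bz)$, and let $\omega$ be a defect at $(s,z_1,r)$ with $|s-t|\leq R^3$. Then $\omega=\omega'+\omega''$, where both parts depend only on $\Lambda_{3r}$ and
\[
\nu\big[e^{cr^{1/4}|\omega'|}\big]\leq C,\qquad|\nu[\omega''G]|\leq Cr^{3/4}\cD_{3r}(G)^{1/2},\qquad|\nu[\omega''f]|\leq Cr^{3/4}\cD_{3r}(\sqrt f)^{1/2}
\]
for every function $G$ and every probability density $f$.
\end{lemma}
\begin{proof}
Replacing $\rho_s$ by $\bar\rho$ changes $\omega$ by at most $Cr^{d/2}R^2/N\leq r^{-1/4}$. We make this replacement and put the error in $\omega'$. The sums $\sum_x\psi'_g(x)\bar g_x$ are then sub-Gaussian with bounded parameter, by Hoeffding's inequality for finitely dependent variables. They carry a factor $r^{-1/2}$, and we put them in $\omega'$ too.

It remains to treat a sum $\sum_x\psi(x)W_x$. Let $l:=\lfloor r^{1/(d+1)}\rfloor$, let $B_x$ be the cube of radius $l$ around $x$, and let $\eta^l(x)$ be the empirical density in $B_x$. Set $V_x:=\nu[W_x\,|\,\eta^l(x)]$. Comparing sampling with and without replacement gives $\nu[\tau_xg\,|\,\eta^l(x)]=\tilde g(\eta^l(x))+O(l^{-d})$. Hence
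\[
|V_x|\leq C\big(l^{-d}+(\eta^l(x)-\bar\rho)^2\big),
\]
and $l^dV_x$ is centered with a bounded exponential moment. Split the sites into $M=(2l+1)^d$ classes in which the $V_x$ are independent. By H\"older's inequality, for $|\lambda|\leq cr^{d/2}$,
\[
\log\nu\big[e^{\lambda\sum_x\psi(x)V_x}\big]\leq\frac1M\sum_x\log\nu\big[e^{\lambda M\psi(x)V_x}\big]\leq C\lambda^2l^{-d}.
\]
Since $l^{d/2}\geq cr^{1/4}$, the sum $\sum_x\psi(x)V_x$ also goes in $\omega'$.

The function $W_x-V_x$ is bounded, and it has mean zero given $\eta^l(x)$ and the configuration outside $B_x$. Write $\hat G$ for this conditional mean of $G$. Then $|\nu[(W_x-V_x)G]|\leq C\|G-\hat G\|$. For $G=\sqrt f$,
\[
|\nu[(W_x-V_x)f]|=|\nu[(W_x-V_x)(G^2-\hat G^2)]|\leq C\|G-\hat G\|.
\]
By (F1), $\|G-\hat G\|^2\leq Cl^2\sum_{b\subset B_x}\|\nabla_bG\|^2$. Sum against $|\psi(x)|$ with the Cauchy--Schwarz inequality. Each bond lies in at most $M$ cubes, and $l^{1+d/2}\leq r^{3/4}$.
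\end{proof}

\subsection{Estimates on the local law of the process}
Fix a smooth function $\vartheta$ with compact support in $(0,1)^d$ such that $\|1-\vartheta\|_{L^2((0,1)^d)}\leq\varepsilon_0$. The constant $\varepsilon_0$ is chosen in Section~\ref{sec:proof_entropy}, and depends only on $d$ and $u_0$. The function $\vartheta_{z,r}:=r^{-d/2}\vartheta((\cdot-z)/r)$ is a fixed multiple of an $r$-bump.

We call a probability $\bQ$ on $\cF_t$ \emph{$(A,r,t)$-admissible} if it has a bounded density with respect to the law $\bP$ of the process, if its relative entropy satisfies $H(\bQ|\bP)\leq A\log N$, and if
\[
\bE_\bQ\big[X_s(\vartheta_{z,r})^2\big]\leq A\log N\qquad\text{for all }z\in\bbT_N\text{ and }s<t.
\]

\begin{proposition}\label{prop:entropy}
Let $\bQ$ be $(A,r,t)$-admissible, and let $\nu$ be frozen at $(t,\bz)$. Let $f_s$ be the density, with respect to $\nu$, of the law under $\bQ$ of $\eta_s$ restricted to $\Lambda_{3r}$. Then, with $J:=[(t-r^2)_+,t]$,
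\[
\sup_{s\in J}\nu[f_s\log f_s]+\int_J\cD_{3r}(\sqrt{f_s})\dd s\leq C(A,k)\log N.
\]
\end{proposition}
The proof is in Section~\ref{sec:proof_entropy}. Combine this bound with Lemma~\ref{lem:defect} and the entropy inequality. For admissible $\bQ$ and any defects $\omega_s$ at $(s,z,r)$, we get
\begin{equation}\label{eq:meandefect}
\int_{(t-r^2)_+}^t\big|\bE_\bQ[\omega_s(\eta_s)]\big|\dd s\leq C(A)\,r^{7/4}\log N.
\end{equation}

\begin{proposition}\label{prop:apriori}
\textup{(i)} For every $q<\infty$, every scale $r$, every $r$-bump $\theta$ and every $t\leq TN^2$,
\[
\|X_t(\theta)\|_{L^q(\bP)}\leq C_q\sqrt{\log N}.
\]
\textup{(ii)} For all $k$ and $K$ there is $K'$ with the following property. If $G$ depends only on the set $\Lambda_R$ associated with $k$ centers, and if $\|G\|_{L^2(\nu_t)}\leq N^{-K'}$, then $\bP(|G(\eta_t)|>N^{-K})\leq N^{-K}$.
\end{proposition}
\begin{proof}
Fix $r$, and let $\sigma_A:=\inf\{s\leq TN^2:\max_zX_s(\vartheta_{z,r})^2>A\log N\}$.

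\emph{Step 1.} We claim that for each $K$ there is $C_K$, independent of $A$, such that for $N\geq N_0(A,K)$, every $r$-bump $\theta$ and every $t$,
\begin{equation}\label{eq:claim}
\bP\big(|X_t(\theta)|>C_K\sqrt{\log N},\ \sigma_A\geq t\big)\leq N^{-K}.
\end{equation}
With $\varphi$ as in Lemma~\ref{lem:flow}, Dynkin's formula reads $X_t(\theta)=X_0(\varphi_0)+M_t+\Xi$, where $\Xi$ is the time integral of the drift in \eqref{eq:split}. By \eqref{eq:kernel}, $\sum_x\varphi_0(x)^2\leq C$, the jumps of $M$ are at most $C/r$, and
\[
\langle M\rangle_t\leq C\int_0^tr^d\ell^{-d-2}\dd s\leq C.
\]
Hoeffding's inequality and Bernstein's inequality for martingales bound $|X_0(\varphi_0)+M_t|$ by $C_K\sqrt{\log N}-1$, outside an event of probability $N^{-K-1}$.

Suppose that the event $\{\Xi>1,\ \sigma_A\geq t\}$ has probability at least $N^{-K-1}$, and let $\bQ$ be $\bP$ conditioned on it. Then $\bQ$ is $(A+K+1,r,t')$-admissible for every $t'\leq t$. On the interval $t-s\in[jr^2,(j+1)r^2]$ we have $\ell^2\geq(1+j)r^2$ and $\sum_y\sup_sp_s(y)\leq C$. Hence \eqref{eq:meandefect} gives
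\[
1\leq\bE_\bQ\,\Xi\leq C(A,K)\,r^{-1/4}\log^2N+T/N,
\]
which is false for large $N$. The same argument applies to $-\Xi$, and \eqref{eq:claim} follows.

\emph{Step 2.} Take a time grid of mesh $N^{-K-2d-3}$. Outside an event of probability $CN^{-K-1}$, no interval of the grid contains two jumps. Apply \eqref{eq:claim} with the exponent $2K+3d+6$ to all grid times and all $\vartheta_{z,r}$. Since the constant in \eqref{eq:claim} does not depend on $A$, we can choose $A=A(K)$ so large that, outside another event of probability $CN^{-K-1}$,
\[
\max_z|X_t(\vartheta_{z,r})|\leq\tfrac12\sqrt{A\log N}\qquad\text{at all grid times }t\leq\sigma_A.
\]
On an interval of the grid with at most one jump, these quantities vary by less than $1$. Therefore $\bP(\sigma_A\leq TN^2)\leq N^{-K}$. Together with \eqref{eq:claim} and the bound $|X_t(\theta)|\leq N$, this proves (i).

\emph{Step 3.} Take $r=R$ and $A=A(K+1)$. Let $\mathcal E:=\{|G|>N^{-K}\}$, so that $\nu(\mathcal E)\leq2N^{2K-2K'}$ by \eqref{eq:frozen}. Suppose that $\bP(\eta_t\in\mathcal E)>N^{-K}$, and condition $\bP$ on $\{\eta_t\in\mathcal E,\ \sigma_A\geq t\}$. The resulting measure is admissible, with a constant that depends only on $K$. Its density $f_t$ vanishes outside $\mathcal E$, so Proposition~\ref{prop:entropy} gives $\log(1/\nu(\mathcal E))\leq C(K,k)\log N$. This is impossible when $K'$ is large.
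\end{proof}

\subsection{The Boltzmann--Gibbs principle}
Two operations act on fields. The first uses the semimartingale decomposition of a regular field.

\begin{proposition}\label{prop:linear}
For every regular weight $w$ of degree at most $k$, there is a defective weight $w'$ of degree at most $k$, with the same scales, such that
\[
\|w'\|\lesssim\|w\|,\qquad\sd\big(\cH(w)-\cH(w')\big)\lesssim N^{-d/2}\|w\|.
\]
\end{proposition}

The second goes back to a regular field and gains a power of $N$. It is essential that this power does not depend on the degree.

\begin{proposition}\label{prop:local}
For all $k$ and $\varepsilon>0$ there is $k'$ with the following property. Let $w$ be a defective weight of degree at most $k$, with scales at most $r_*\leq n^2N^{-\varepsilon}$. Then there is a regular weight $w'$ of degree at most $k'$, with scales at most $r_*N^\varepsilon$, such that
\[
\|w'\|\leq Cn^{-1/9}\|w\|,\qquad\sd\big(\cH(w)-\cH(w')\big)\leq N^{-(d+1)/2}\|w\|.
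\]
\end{proposition}
These propositions are proved in Sections~\ref{sec:proof_linear} and~\ref{sec:proof_local}.

\begin{proof}[Proof of Theorem~\ref{th:BG}]
Include $g$ in $\cG$. Inserting the partition of unity at scale $n$, we can write
\[
N^{-d}\int_0^T\sum_x\psi_t(x)W^g_{tN^2,x}\dd t=\cH(w_0).
\]
Here $w_0$ is defective, of degree one and scale $n$, and it gives the mass $N^{-d-2}n^d\|\psi_{s/N^2}\|_\infty\dd s$ to each center $y\in\bbG_n$. By H\"older's inequality on each $I_q$,
\[
\|w_0\|\leq C\Big(\int_0^T\|\psi_t\|_\infty^{3/2}\dd t\Big)^{2/3}.
\]
The same representation holds for $N^{-1}\bar g$, because $N^{-1}\leq n^{-1/2}$.

Let $j_*:=\lceil10d/\gamma\rceil$ and $\varepsilon:=\gamma/j_*$. For $j<j_*$, define $w_{j+1}$ by applying Proposition~\ref{prop:local} and then Proposition~\ref{prop:linear} to $w_j$. The scales of $w_j$ are at most $nN^{j\varepsilon}\leq n^2$, and the degrees are bounded independently of $N$. For large $N$,
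\[
\|w_{j+1}\|\leq n^{-1/10}\|w_j\|,\qquad\sd\big(\cH(w_j)-\cH(w_{j+1})\big)\leq n^{-1/10}N^{-d/2}\|w_j\|.
\]
Every defect satisfies $|r^{-d/2}\omega|\leq C$. Thus, by Proposition~\ref{prop:apriori}(i),
\[
\|\cH(w_{j_*})\|_{L^2(\bP)}\lesssim\|w_{j_*}\|\leq N^{-d}\|w_0\|.
\]
Summing, $\sd(\cH(w_0))\leq Cn^{-1/10}N^{-d/2}\|w_0\|$. This is \eqref{eq:BG}, since $\kappa=\gamma/10$.
\end{proof}

\subsection{Tightness of the fluctuation process}
Here and in Section~\ref{sec:conv}, times are macroscopic. Let $f_s(x)$ be smooth. Apply Dynkin's formula and Proposition~\ref{prop:drift} to $\varphi_{sN^2}(x)=N^{-d/2}f_s(x/N)$, and subtract expectations:
\begin{equation}\label{eq:Y}
Y^N_t(f_t)=Y^N_0(f_0)+\int_0^tY^N_s(\partial_sf_s+\cA_sf_s)\dd s+M^N_t(f)+\Xi^N_t(f).
\end{equation}
The martingale $M^N(f)$ has jumps of order $N^{-d/2-1}$, and
\begin{equation}\label{eq:bracket}
\langle M^N(f)\rangle_t=\int_0^tN^{2-d}\sum_{x,i}\Big(f_s\big(\tfrac{x+e_i}N\big)-f_s\big(\tfrac xN\big)\Big)^2\,\tau_xg_i(\eta_{sN^2})\dd s,
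\end{equation}
where $g_i:=c_i\,(\eta(0)-\eta(e_i))^2$. The continuous process $\Xi^N(f)$ is the centered time integral of the second and third terms on the right of \eqref{eq:drift}. Theorem~\ref{th:BG} applies to both, and gives
\begin{equation}\label{eq:Xi}
\bE\big|\Xi^N_t(f)-\Xi^N_s(f)\big|^2\leq CN^{-2\kappa}|t-s|^{4/3}\sup_v\|f_v\|^2_{C^3}.
\end{equation}

\begin{theorem}\label{th:tight}
For $p>\frac d2+5$, the laws of $Y^N$ are tight in $D([0,T],H^{-p}(\bbT^d))$, and every limit point has continuous paths.
\end{theorem}
\begin{proof}
Taking $f_s=S_{s,t}f$ in \eqref{eq:Y} gives $\bE[Y^N_t(f)^2]\leq C\|f\|_{C^3}^2$. Now let $f$ be independent of time. The integrand in \eqref{eq:Y} has second moment at most $C\|f\|^2_{C^5}$. The bracket \eqref{eq:bracket} is Lipschitz in $t$ with constant $C\|f\|_{C^1}^2$. By \eqref{eq:Xi} and Kolmogorov's chaining argument,
\[
\bE\sup_t\Xi^N_t(f)^2\leq CN^{-2\kappa}\|f\|^2_{C^3}.
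\]
Hence $Y^N(f)$ is tight with continuous limits, and $\bE\sup_tY^N_t(f)^2\leq C\|f\|_{C^5}^2$. Apply this to the Fourier basis. The series $\sum_{j\in\bbZ^d}(1+|j|)^{10-2p}$ converges, so the high modes are small in $H^{-p}$, uniformly in $t$ and $N$.
\end{proof}

\section{Convergence of the fluctuation process}\label{sec:conv}
\subsection{Identification of the initial value and the martingale part}
By (A3) and Lindeberg's theorem, $Y^N_0(f)$ converges to a centered Gaussian variable with variance $\int\chi(u_0)f^2\dd x$.

\begin{proposition}\label{prop:bracket}
Let $f$ be smooth in space and piecewise smooth in time. Then, in probability,
\[
\langle M^N(f)\rangle_t\longrightarrow2\sum_i\int_0^t\!\int_{\bbT^d}\chi(u_s)D_i(u_s)(\partial_if_s)^2\dd x\dd s.
\]
\end{proposition}
\begin{proof}
We have $\tilde g_i=2\chi D_i$. It is therefore enough to show that
\[
\int_0^tN^{-d}\sum_x\psi_s(x/N)\,\bar g_{sN^2,x}\dd s\longrightarrow0
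\]
for $g\in\cG$ and $\psi$ bounded in $C^3$ uniformly in time. Write $\bar g=W^g+\tilde g'(\rho)(\eta-\rho)$.

At each time, the second part is a combination of variables $X(\theta)$, with $n$-bumps $\theta$ and coefficients of total size $Cn^{-d/2}$. It vanishes in $L^2(\bP)$ by Proposition~\ref{prop:apriori}(i). The variance of the first part vanishes by Theorem~\ref{th:BG}. Its mean vanishes by \eqref{eq:meandefect} with $r=n$, since Proposition~\ref{prop:apriori}(i) shows that $\bP$ itself is admissible.
\end{proof}

\subsection{Identification of the limit}
\begin{proof}[Proof of Theorem~\ref{th:clt}]
Take finitely many times $t_j$ and smooth functions $f^j$, and put $f_s:=\sum_j\mathbf 1_{s\leq t_j}S_{s,t_j}f^j$. By \eqref{eq:Y} and \eqref{eq:Xi},
\[
\sum_jY^N_{t_j}(f^j)=Y^N_0(f_0)+M^N_T(f)+O(N^{-\kappa})\qquad\text{in }L^2(\bP).
\]
The martingale has vanishing jumps, and its bracket has a deterministic limit by Proposition~\ref{prop:bracket}. Apply the martingale central limit theorem \cite[Theorem~7.1.4]{EK} conditionally on $\eta_0$. The first two terms on the right converge jointly to independent centered Gaussian variables, and the sum of their variances is the one prescribed by \eqref{eq:cov}. The finite-dimensional distributions thus converge, and Theorem~\ref{th:tight} completes the proof.
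\end{proof}

\section{Proofs}\label{sec:proofs}
\subsection{Proof of Proposition~\ref{prop:entropy}}\label{sec:proof_entropy}
For small $\epsilon$, the measure $(1-\epsilon)\bQ+\epsilon\bP$ is $(2A,r,t)$-admissible. By letting $\epsilon\to0$ at the end, we may assume that $\mathrm d\bQ/\mathrm d\bP$ is bounded away from $0$. Every configuration then has positive probability at each time.

By Girsanov's theorem for jump processes, exchanges across $b$ occur under $\bQ$ with a predictable intensity $c_bv_b$, and
\begin{equation}\label{eq:cost}
\int_0^t\cI(s)\dd s\leq H(\bQ|\bP),\qquad\cI:=\sum_b\cI_b,\qquad\cI_b:=\bE_\bQ\big[c_b(v_b\log v_b-v_b+1)\big].
\end{equation}
For $\Lambda\subset\Lambda_{R^2}$, let $g_\Lambda^2$ be the density with respect to $\nu$ of the marginal of $\eta_s$ on $\Lambda$, and let $H_\Lambda:=\nu[g_\Lambda^2\log g_\Lambda^2]$. We write $g_j$ and $H_j$ when $\Lambda=\Lambda_j$. By convexity, $H_\Lambda$ increases with $\Lambda$, and so does $\|\nabla_bg_\Lambda\|$ as long as $b\subset\Lambda$.

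\begin{lemma}\label{lem:flux}
For $\beta\in(0,1]$, $j<R^2$ and almost every $s$,
\begin{equation}\label{eq:flux}
\frac{\mathrm dH_j}{\mathrm ds}\leq-c\,\cD_j(g_j)+2\sum_{b\in E_j}\cI_b+\frac C\beta\sum_{b\in E_{j+1}\setminus E_j}\big(\cI_b+\|\nabla_bg_{j+1}\|^2\big)+C\beta(H_{j+1}-H_j).
\end{equation}
\end{lemma}
\begin{proof}
With $y_b:=\nabla_b\log g_j$, the derivative equals $2\sum_{b\in E_{j+1}}\bE_\bQ[c_bv_by_b]$. We use Young's inequality
\begin{equation}\label{eq:young}
vy\leq\beta^{-1}(v\log v-v+1)+\beta^{-1}(e^{\beta y}-1).
\end{equation}
Recall that $\nu$ and $c_b$ are invariant under $\eta\mapsto\eta^b$. For $b\in E_j$, apply \eqref{eq:young} with $1$ in place of $\beta$. The contribution of $b$ is at most
\[
2\cI_b+2\nu[c_bg_j\nabla_bg_j]=2\cI_b-\nu[c_b(\nabla_bg_j)^2].
\]

For $b\in E_{j+1}\setminus E_j$, let $g:=g_{\Lambda_j\cup S_b}$. Since $S_b$ has boundedly many sites, $g\leq Cg_j$. The contribution of $b$ is at most
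\[
\frac2\beta\,\cI_b+\frac2\beta\,\nu\big[c_bg^2(e^{\beta y_b}-1)\big].
\]
Pair each $\eta$ such that $y=y_b(\eta)>0$ with $\eta^b$, and write $g':=g(\eta^b)$. Then
\begin{align*}
g^2(e^{\beta y}-1)+g'^2(e^{-\beta y}-1)&=(g^2-g'^2)(1-e^{-\beta y})+g^2(e^{\beta y}+e^{-\beta y}-2)\\
&\leq2\beta\,|\nabla_bg|\,gy+\beta^2g^2(e^y-1)^2.
\end{align*}
Moreover $gy\leq g(e^y-1)\leq C\nabla_bg_j$. It follows that
\[
\frac1\beta\,\nu\big[c_bg^2(e^{\beta y_b}-1)\big]\leq\frac C\beta\|\nabla_bg\|^2+C\beta\|\nabla_bg_j\|^2\leq\frac C\beta\|\nabla_bg_{j+1}\|^2+C\beta\|g-g_j\|^2.
\]
The squared Hellinger distance is bounded by the relative entropy, so $\|g-g_j\|^2\leq H_{\Lambda_j\cup S_b}-H_j$. Split the bonds into boundedly many classes in which the sets $S_b$ are disjoint. Given the configuration in $\Lambda_j$, relative entropy with respect to a product measure is superadditive. Hence these differences sum to at most $H_{j+1}-H_j$ over each class.
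\end{proof}

Let $\lambda:=Mr$, where $M\geq2$ is an integer to be chosen, and set
\[
\bH:=\frac1\lambda\sum_{j<R^2}e^{-j/\lambda}H_j,\qquad\bD:=\frac1\lambda\sum_{j<R^2}e^{-j/\lambda}\cD_j(g_j).
\]
Sum \eqref{eq:flux} with these weights and with $\beta=C_1/\lambda$. A bond $b\in E_{j+1}\setminus E_j$ contributes $CC_1^{-1}e^{-j/\lambda}\|\nabla_bg_{j+1}\|^2$ as a boundary bond. Through the indices $j+1,\dots,j+\lambda$, it contributes at least $e^{-1}e^{-j/\lambda}\|\nabla_bg_{j+1}\|^2$ to $\bD$. For a large constant $C_1$, the boundary terms are therefore absorbed by half of the dissipation. Summing the last term of \eqref{eq:flux} by parts, we obtain
\begin{equation}\label{eq:weighted}
\bH'\leq-c\,\bD+C\lambda^{-2}\bH+C\,\cI+N^Ce^{-R^2/\lambda}.
\end{equation}
The constants do not depend on $M$. The last term accounts for the indices $j\geq R^2-\lambda-1$, for which we use $H_j\leq CN^d$ and $\|\nabla_bg_j\|\leq2$.

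We now bound $\bH$ in terms of $\bD$, at a time $s\in[(t-R^3)_+,t)$. Let $j<R^2-2r$. Cover $\Lambda_j$ by $n_j\leq Ck(1+j/r)^d$ disjoint cubes $B=z_B+\{0,\dots,r-1\}^d$ that meet it. Let $U$ be their union, and let $\xi_B:=r^{-d/2}\sum_{x\in B}(\eta(x)-\bar\rho)$.

Decompose $H_U$ according to the numbers of particles in the cubes. By (F1), the conditional part is at most $Cr^2\cD_{j+2r}(g_{j+2r})$. By the usual lower bound on binomial probabilities, each possible value $\xi$ of $\xi_B$ has $\nu$-probability at least $(r^d+1)^{-1}e^{-C\xi^2}$. Thus
\[
H_U\leq Cr^2\cD_{j+2r}(g_{j+2r})+C\sum_B\big(\log N+\bE_\bQ[\xi_B^2]\big),
\]
where $C$ depends only on $d$ and $u_0$.

By \eqref{eq:frozen}, $\xi_B=X_s(\vartheta_{z_B,r})+\xi_B'+o(1)$, where $\xi'_B$ is a linear form in $(\eta(x)-\bar\rho)_{x\in B}$ whose coefficients have $\ell^2$ norm at most $2\varepsilon_0$. The $\xi'_B$ are independent under $\nu$, and Hoeffding's lemma gives $\nu[\exp(\xi_B'^2/4\varepsilon_0^2)]\leq\sqrt2$. By the entropy inequality,
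\[
\sum_B\bE_\bQ[\xi_B'^2]\leq4\varepsilon_0^2(H_U+n_j).
\]
We fix $\varepsilon_0$ so small that this multiple of $H_U$ is absorbed. Admissibility then gives
\[
H_j\leq H_U\leq Cr^2\cD_{j+2r}(g_{j+2r})+C(1+A)\,n_j\log N.
\]
Summing over $j$, we get $\bH\leq Cr^2\bD+C(A,k,M)\log N$, where the first constant does not depend on $M$.

For $M$ large enough, \eqref{eq:weighted} therefore yields
\[
\bH'\leq-c\,\bD-c\,r^{-2}\bH+C\,\cI+C(A,k)\,r^{-2}\log N.
\]
Integrate from $t_0:=(t-R^3)_+$. If $t_0=0$, then $\bH(0)\leq C(H(\bQ|\bP)+1)$ by (A3) and \eqref{eq:frozen}. If $t_0>0$, then $\bH(t_0)\leq CN^d$, and this is damped by a factor $e^{-cR}$ before time $t-r^2$. In both cases \eqref{eq:cost} gives $\sup_J\bH\leq C(A,k)\log N$. A second integration, over $J$, gives the same bound for $\int_J\bD$. By monotonicity in $j$, $H_{3r}\leq C\bH$ and $\cD_{3r}(g_{3r})\leq C\bD$. \qed

\subsection{Proof of Proposition~\ref{prop:linear}}\label{sec:proof_linear}
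Consider a regular term $m$. Let $\varphi^i_s$ and $p^i_s$ be given by Lemma~\ref{lem:flow} for the bump $\theta_i$, and write $X^i_s:=X_s(\varphi_s^i)$. By \eqref{eq:split} and Proposition~\ref{prop:apriori}(i),
\begin{equation}\label{eq:moments}
\|X^i_s\|_{L^q(\bP)}\leq C_q\sqrt{\log N}\qquad\text{for all }q<\infty.
\end{equation}
Dynkin's formula gives $\prod_iX^i_t=\prod_iX^i_0+M^m_t+\int_0^t\Theta^m_s\dd s$, where
\begin{equation}\label{eq:ito}
\Theta^m_s=\sum_i\big((\partial_s+L)X^i_s\big)\prod_{j\neq i}X^j_s+\sum_{|I|\geq2}\Big(\sum_bc_b\prod_{i\in I}\nabla_bX^i_s\Big)\prod_{j\notin I}X^j_s.
\end{equation}
We multiply by $r^{-d/2}$, integrate against $w$, and study the three resulting parts.

\subsubsection*{Form of the drift}
For $b=\{x,x+e_l\}$,
\[
c_b\prod_{i\in I}\nabla_bX^i_s=\Big(\prod_{i\in I}\mathrm d^+_l\varphi^i_s(x)\Big)\tau_xg,\qquad g=c_l\,(\eta(0)-\eta(e_l))^{|I|}\in\cG.
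\]
Fix $i\in I$. By \eqref{eq:kernel}, on the support of $\zeta_y$ the coefficient of $\tau_xg$ is at most $C\ell^{-2}r^{-d}p^i_s(y)$ in absolute value. Write $\tau_xg=\bar g_{s,x}+\tilde g(\rho_s(x))$ and use $r^{-d/2}\leq r^{-1/2}$. The sum over $b$ in \eqref{eq:ito} then has the form
\[
C\ell^{-2}\sum_{y\in\bbG_r}p^i_s(y)\,\omega_y+\text{a deterministic quantity of size }O(\ell^{-2}),
\]
where $\omega_y$ is a defect at $(s,y,r)$. By \eqref{eq:split}, $(\partial_s+L)X^i_s$ has the same form.

Expand the other factors $X^j_s$ in bumps, using \eqref{eq:split} again. We see that $r^{-d/2}\Theta^m_s\dd s$ is a deterministic quantity, plus defective terms of degree at most $k$, plus regular terms of degree at most $k-1$. The new terms have time $s$ and scale $r$. Their centers $y_j\in\bbG_r$ are indexed by a subset of the original indices, and their weights are at most $C\ell^{-2}\prod_jp_s^j(y_j)\dd s$ in absolute value.

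\subsubsection*{Size of the new weights}
Covering the torus by cubes of radius $R$ gives, for all $\lambda\geq R$, $x$ and $q$,
\begin{equation}\label{eq:cover}
\int_{\{t\in I_q\}}\sum_ie^{-c|z_i-x|/\lambda}\,|w|(\mathrm dm)\leq C(\lambda/N)^d\alpha_q.
\end{equation}
Let $s\in I_q$ and $t\in I_{q+j}$ with $s\leq t$, and put $\lambda_j:=\max(R,\sqrt{jR})$. Then $\ell\leq C\lambda_j$, and $\ell\geq c\lambda_j$ if $j>R$. Consequently,
\[
\sum_{y\in\bbG_r,\,|y-x|\leq R}p^i_s(y)\leq C\Big(\frac R{\lambda_j}\Big)^de^{-c|z_i-x|/\lambda_j},\qquad\int_{I_q\cap[0,t]}\frac{\mathrm ds}{\ell^2}\leq\frac{C\log N}{1+j}.
\]
By \eqref{eq:cover}, the sequence $\alpha'$ of the new weights satisfies $\alpha'_q\lesssim\sum_{j\geq0}\alpha_{q+j}/(1+j)$. Only indices $j\leq TN^2/R$ occur, so Young's convolution inequality shows that the new weights have norm $\lesssim\|w\|$.

\subsubsection*{The martingale and the initial value}
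Define
\[
U_s(\eta):=\int_{\{t\geq s\}}r^{-d/2}\prod_iX^i_s\;w(\mathrm dm).
\]
The initial part is $U_0(\eta_0)$. The martingale part has second moment $\bE\int\sum_bc_b(\nabla_bU_s)^2\dd s$.

Let $\mu_j:=R^d$ for $j\leq R$ and $\mu_j:=(jR)^{-1/2}$ for $R<j\leq TN^2/R$. By \eqref{eq:moments}, \eqref{eq:kernel} and \eqref{eq:cover}, for $s\in I_q$ and $b\ni x$,
\[
\|\nabla_bU_s(\eta_s)\|_{L^2(\bP)}\lesssim\int_{\{t\geq s\}}\sum_i\ell^{-d-1}e^{-|x-z_i|/\ell}\,|w|(\mathrm dm)\leq CN^{-d}\sum_{j\geq0}\mu_j\alpha_{q+j}.
\]
By \eqref{eq:scales}, $\|\mu\|_{\ell^{6/5}}\leq CR^{-1/2}(N^2/R)^{1/3}$. By Young's inequality, the second moment of the martingale is
\[
\lesssim N^{-d}R\,\|\mu\|^2_{\ell^{6/5}}\|\alpha\|^2_{\ell^{3/2}}\leq CN^{-d}\|w\|^2.
\]
In the same way, flipping one occupation variable changes $U_0(\eta_0)$ by a quantity whose $L^2(\bP)$ norm is
\[
\lesssim N^{-d}\Big(R^d\sum_{j\leq R}\alpha_j+\sum_j\alpha_j\Big)\leq N^{-d}\big(CR^{d+1/3}\|\alpha\|_{\ell^{3/2}}+\|\alpha\|_{\ell^1}\big)\leq CN^{-d}\|w\|.
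\]
The Efron--Stein inequality gives $\sd(U_0(\eta_0))\lesssim N^{-d/2}\|w\|$.

Thus, up to a variable of standard deviation $\lesssim N^{-d/2}\|w\|$, the field $\cH(w)$ is the sum of a defective field and of a regular field of degree at most $k-1$. Both have weights of norm $\lesssim\|w\|$. Induction on $k$ completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:local}}\label{sec:proof_local}
Let $\nu$ be frozen at $(t,\bz)$. Let $\sP_s$ be the semigroup generated by $\sum_{b\in E_R}c_b\nabla_b$ on functions of the configuration in $\Lambda_R$. It is self-adjoint in $L^2(\nu)$, and the spectral theorem gives
\begin{equation}\label{eq:smoothing}
\cD_R(\sP_sG)\leq Cs^{-1}\|G\|^2.
\end{equation}
We write $G_\Lambda$ for the conditional expectation of $G$ under $\nu$ given the configuration in $\Lambda$. Set $G_j:=G_{\Lambda_j}$ for $j\leq R$, $G_j:=G$ for $j>R$, and $G_{-1}:=0$. Localization at scale $r$ is measured by the norm
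\[
\|G\|^2_{(r)}:=\sum_{j\geq0}e^{j/r}\|G_j-G_{j-1}\|^2.
\]

\begin{lemma}\label{lem:cutoff}
For every scale $r$, $\|\sP_{r^2}G\|_{(r)}\leq C\|G\|_{(r)}$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:flux} to the dynamics in $\Lambda_R$, with no change of measure. Then $\cI=0$, and \eqref{eq:flux} holds for all $j\geq0$ if $\Lambda_j$ is replaced by $\Lambda_{j\wedge R}$. Summing over all $j\geq0$ with $\lambda=r$ gives \eqref{eq:weighted} without its last two terms. Hence $\bH(r^2)\leq C\bH(0)$.

Start from the density $1+\epsilon G$, where $\nu[G]=0$, and let $\epsilon\to0$. It follows that $\sP_{r^2}$ is bounded for the quadratic form
\[
\sum_{j\geq0}e^{-j/r}\|G_j\|^2=(1-e^{-1/r})^{-1}\sum_{j\geq0}e^{-j/r}\|G_j-G_{j-1}\|^2.
\]
The restriction $\nu[G]=0$ can be dropped, since constants are preserved and are orthogonal to centered functions for this form. The dual norm is a multiple of $\|\cdot\|_{(r)}$, and $\sP_{r^2}$ is self-adjoint.
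\end{proof}

The next lemma says that, after a diffusive time, a localized observable is a polynomial up to a small fraction of its norm.

\begin{lemma}\label{lem:poly}
For all $k$ and $\delta>0$ there are $k'$ and $C$ with the following property. Let $n\leq r\leq n^2$ and $s\in[(t-R)_+,t]$. For every $F$ one can write
\[
\sP_{r^2}F=\cP+F',\qquad\|F'\|_{(2r)}\leq\delta\|F\|_{(r)}.
\]
Here $\cP$ is a polynomial of degree at most $k'$ in variables $X_s(\theta)$, the $\theta$ being $r$-bumps centered within distance $Cr$ of $\bz$. The sum of the absolute values of its coefficients is at most $C\|F\|_{(r)}$.
\end{lemma}
\begin{proof}
Assume $\|F\|_{(r)}=1$, and let $G:=\sP_{r^2}F$. By Lemma~\ref{lem:cutoff} and \eqref{eq:smoothing}, $\|G\|_{(r)}\leq C$ and $\cD_R(G)\leq Cr^{-2}$.

\emph{Step 1: cutoff in space.} For an integer $M$, let
\[
\tilde G:=\frac1r\sum_{j=Mr}^{(M+1)r-1}G_j.
\]
Then $\|G-\tilde G\|_{(2r)}\leq e^{-M/4}\|G\|_{(r)}$. Fix $M$ so that this is at most $\delta/2$. Every function below depends only on $\Lambda_{(M+2)r}$, and for such functions $\|\cdot\|_{(2r)}\leq e^{(M+2)/4}\|\cdot\|$. It is thus enough to approximate $\tilde G$ in $L^2(\nu)$ to any prescribed accuracy.

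Let $b\in E_{i+1}\setminus E_i$, with $i<R$. Then $\nabla_bG_j=0$ for $j<i$, and $\nabla_bG_j=(\nabla_bG)_j$ for $j>i$. For $j=i$,
\[
\|\nabla_bG_i\|\leq\|\nabla_bG\|+2\|G_{\Lambda_i\cup S_b}-G_i\|.
\]
For bonds with disjoint sets $S_b$, the functions $G_{\Lambda_i\cup S_b}-G_i$ are projections of $G_{i+1}-G_i$ on mutually orthogonal subspaces. For $b\in E_0$, $\nabla_b$ commutes with all these conditional expectations. Therefore
\begin{equation}\label{eq:energy}
\cD_R(\tilde G)\leq2\cD_R(G)+Cr^{-2}\sum_i\|G_{i+1}-G_i\|^2\leq Cr^{-2}.
\end{equation}

\emph{Step 2: cutoff in degree.} The set $U:=\Lambda_{(M+1)r}$ is a union of $k$ cubes. Hence there is an integer $v\leq Cr$ such that $U+ve_1$ is disjoint from $U$. For $x\in U$, exchanging the contents of $x$ and $x+ve_1$ acts on $\tilde G$ as an independent resampling of $\eta(x)$. This exchange is a product of $2v-1$ exchanges across the bonds of the segment between the two sites, and each of them preserves $\nu$.

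Let $\Pi_j$ be the orthogonal projection on the span of the products of $j$ distinct variables $\eta(x)-\bar\rho$. Every bond belongs to at most $v$ of the segments, so \eqref{eq:energy} gives
\[
\sum_jj\|\Pi_j\tilde G\|^2=\frac12\sum_{x\in U}\big\|\tilde G(\eta^{\{x,x+ve_1\}})-\tilde G(\eta)\big\|^2\leq Cv^2\cD_R(\tilde G)\leq C.
\]
Hence $G':=\sum_{j\leq k'}\Pi_j\tilde G$ satisfies $\|\tilde G-G'\|^2\leq C/k'$.

\emph{Step 3: coarse-graining.} Cover $U$ by disjoint cubes $B$ of side $l:=\lfloor\epsilon r\rfloor$ that meet it. Their number is bounded in terms of $k$, $M$ and $\epsilon$. Let $\Gamma$ be the conditional expectation given the variables $\xi_B:=l^{-d/2}\sum_{x\in B}(\eta(x)-\bar\rho)$. By (F1) and \eqref{eq:energy}, $\|\tilde G-\Gamma\tilde G\|\leq C\epsilon$. Thus
\[
\|\tilde G-\Gamma G'\|\leq C\epsilon+C/\sqrt{k'}.
\]
Fix $\epsilon$ small and $k'$ large.

The operator $\Gamma$ averages over the permutations of the sites inside each cube. So $\Gamma G'$ is a polynomial of degree at most $k'$ in the $\xi_B$, and its norm is at most $1$. The $\xi_B$ are independent, and their moments approach those of nondegenerate Gaussian variables, uniformly in $\bar\rho$. For large $N$, the Gram matrix of the monomials of degree at most $k'$ is therefore uniformly positive definite. It follows that the coefficients of $\Gamma G'$ are bounded.

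\emph{Step 4: smoothing.} Replace $l^{-d/2}\mathbf 1_B$ by a rescaled copy $\theta_B$ of a fixed smooth function, supported in $B$ and at $\ell^2$ distance at most $\epsilon'$. By Hoeffding's inequality and \eqref{eq:frozen}, $\xi_B-X_s(\theta_B)$ has $L^q(\nu)$ norm at most $C_q\epsilon'+o(1)$ for every $q$. Let $\cP$ be obtained from $\Gamma G'$ by substituting $X_s(\theta_B)$ for $\xi_B$. By H\"older's inequality, $\|\cP-\Gamma G'\|\leq C\epsilon'+o(1)$, with $C$ independent of $\epsilon'$. Fix $\epsilon'$ small. Each $\theta_B$ is then a bounded multiple of an $r$-bump.
\end{proof}

We now iterate Lemma~\ref{lem:poly}. The scale doubles at each step, while the error is multiplied by $\delta$, which is as small as we please. This gives any polynomial precision with a bounded degree.

\begin{lemma}\label{lem:replace}
For all $k$ and $\varepsilon>0$ there is $k'$ with the following property. Let $m$ be a defective term of degree $k$, time $t\geq R$ and scale $r\leq n^2N^{-\varepsilon}$. There are a number $\beta_0$ and finitely many regular terms $m_j$ with coefficients $\beta_j$, $j\geq1$, such that:
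\begin{enumerate}
\item each $m_j$ has degree at most $k'$, scale at most $rN^\varepsilon$, time in $[t-R,t]$, and centers within distance $R$ of the set of centers of $m$;
\item $\sum_{j\geq1}|\beta_j|\leq Cn^{-1/9}$;
\item the variable $Z_m:=\langle m\rangle-\beta_0-\sum_{j\geq1}\beta_j\langle m_j\rangle$ satisfies
\[
|Z_m|\leq N^C,\qquad\|Z_m\|_{L^4(\bP)}\lesssim1,\qquad\big\|\bE[Z_m\,|\,\cF_{t-R}]\big\|_{L^2(\bP)}\leq N^{-d-2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F:=\omega\prod_{i\geq2}X_t(\theta_i)$, so that $\langle m\rangle=r^{-d/2}F(\eta_t)$. Freeze $\nu$ at the time and the centers of $m$. The function $F$ depends only on $\Lambda_{3r}$. By Hoeffding's inequality and \eqref{eq:frozen}, each of its factors has uniformly sub-Gaussian tails under $\nu$. Hence $\|F\|_{(r)}\leq C$.

\emph{Step 1: the gain.} Let $\Psi$ be the product of the variables $X_t(\theta_i)$, $i\geq2$, each truncated at the levels $\pm\log N$. Then
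\[
\|F-\omega\Psi\|\leq N^{-1},\qquad|\Psi|\lesssim1,\qquad\sum_b\|\nabla_b\Psi\|_\infty^2\lesssim r^{-2}.
\]
Let $G=\sP_{r^2}G^*$ with $\|G^*\|\leq1$. By \eqref{eq:smoothing}, $\|\Psi G\|\lesssim1$ and $\cD_R(\Psi G)\lesssim r^{-2}$. Lemma~\ref{lem:defect} gives $|\nu[\omega\Psi G]|\lesssim r^{-1/4}$. By duality, $F^1:=\sP_{r^2}F$ satisfies $\|F^1\|\lesssim r^{-1/4}$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:cutoff} then give
\[
\|F^1\|_{(2r)}\leq\|F^1\|^{1/2}\,\|F^1\|_{(r)}^{1/2}\leq r^{-1/9}.
\]

\emph{Step 2: the iteration.} Let $K'$ be given by Proposition~\ref{prop:apriori}(ii) for $k$ and $K:=4d+12$. Let $J:=\lfloor\varepsilon\log_2N\rfloor$. Choose $\delta\leq2^{-d/2-1}$, independent of $N$, such that $\delta^J\leq N^{-K'-1}$. Set $r_j:=2^jr$ and $s_j:=r_0^2+\dots+r_j^2$, so that $r_J\leq n^2$ and $s_J\leq2n^4$.

For $j=1,\dots,J$, apply Lemma~\ref{lem:poly} with the scale $r_j$ and the time $t-s_j$:
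\[
\sP_{r_j^2}F^j=\cP_j+F^{j+1},\qquad\|F^{j+1}\|_{(r_{j+1})}\leq\delta^jr^{-1/9}.
\]
The coefficients of $\cP_j$ have total size at most $C\delta^{j-1}r^{-1/9}$. By induction,
\begin{equation}\label{eq:telescope}
F^{J+1}=\sP_{s_J}F-\sum_{j=1}^J\sP_{s_J-s_j}\cP_j,\qquad\|F^{J+1}\|\leq N^{-K'-1}.
\end{equation}
Define
\[
Z_m:=r^{-d/2}\Big(F(\eta_t)-\sum_{j=1}^J\cP_j(\eta_{t-s_j})\Big).
\]
The nonconstant monomials of $\cP_j$ give regular terms of scale $r_j$. The total size of their coefficients is at most $C\sum_j2^{jd/2}\delta^{j-1}r^{-1/9}\leq Cn^{-1/9}$. This proves (1) and (2). The first bound in (3) holds because the degrees are bounded. The second follows from Proposition~\ref{prop:apriori}(i) and $|r^{-d/2}\omega|\leq C$.

\emph{Step 3: the conditional mean.} The functions $F$ and $\cP_j$ are bounded by $N^C$, and they depend only on sites within distance $Cn^2$ of $\bz$. Moreover $s_J=o(R)$. By (F2), replacing $\sP$ by the true semigroup in \eqref{eq:telescope} makes a uniform error of at most $N^Ce^{-cR}$. Hence
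\[
\bE[Z_m\,|\,\cF_{t-s_J}]=r^{-d/2}F^{J+1}(\eta_{t-s_J})+O(N^Ce^{-cR}).
\]
By \eqref{eq:telescope}, \eqref{eq:frozen} and Proposition~\ref{prop:apriori}(ii), this is at most $2N^{-K}$ in absolute value outside an event of probability $N^{-K}$. Its $L^2(\bP)$ norm is therefore at most
\[
2N^{-K}+N^{-K/4}\|Z_m\|_{L^4(\bP)}\leq N^{-d-2}.
\]
Since $s_J\leq R$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Apply Lemma~\ref{lem:replace} to each term with $t\geq2R$. The construction is explicit, hence measurable in $m$. Set
\[
w':=\int_{\{t\geq2R\}}\sum_{j\geq1}\beta_j\,\delta_{m_j}\;w(\mathrm dm).
\]
Times and centers move by at most $R$, so $\|w'\|\leq Cn^{-1/9}\|w\|$. For the terms with $t<2R$, put $Z_m:=\langle m\rangle-\bE\langle m\rangle$. Up to a deterministic quantity, $\cH(w)-\cH(w')=\int Z_m\,w(\mathrm dm)$. We bound separately the second moments of the parts $t\geq2R$ and $t<2R$ of this integral.

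Call two terms $m$ and $m'$ \emph{neighbors} if $|t-t'|\leq2R$ and some center of $m$ is within distance $C_2R$ of some center of $m'$. Here $C_2$ is a large constant. We claim that, for two terms in the same part that are not neighbors,
\begin{equation}\label{eq:far}
|\bE[Z_mZ_{m'}]|\lesssim N^{-d-2}.
\end{equation}
Suppose first that $2R\leq t'\leq t$. If $t'\leq t-R$, condition on $\cF_{t-R}$ and use Lemma~\ref{lem:replace}(3). Otherwise the two sets of centers are at distance more than $C_2R$. By (F2), outside an event of probability $N^Ce^{-R}$, the variables $Z_m$ and $Z_{m'}$ coincide with functions of $\eta_{t-2R}$ and of two disjoint families of later clock rings. Their covariance given $\cF_{t-2R}$ is thus $O(N^Ce^{-R})$. Both conditional means have $L^2(\bP)$ norm at most $N^{-d-2}$, because $t-2R\leq t'-R$.

If instead $t,t'<2R$, then (F2) and (A3) show that $Z_m$ and $Z_{m'}$ are independent up to the same error, and both are centered. This proves \eqref{eq:far}.

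For neighbors we only use $|\bE[Z_mZ_{m'}]|\lesssim1$. By Definition~\ref{def:field} and \eqref{eq:scales}, the pairs of neighbors have $|w|\otimes|w|$-measure at most
\[
C(R/N)^d\sum_{|q-q'|\leq3}\alpha_q\alpha_{q'}\leq C(R/N)^d\|\alpha\|^2_{\ell^{3/2}}\leq CN^{-d-13/12}\|w\|^2.
\]
The total mass of $|w|$ is at most $C\|w\|$. Hence $\bE\big(\int Z_m\,w(\mathrm dm)\big)^2\leq N^{-d-1}\|w\|^2$ for large $N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M.~Avellaneda and F.-H.~Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).

\bibitem{BR} T.~Brox and H.~Rost, \emph{Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities}, Ann. Probab. 12 (1984).

\bibitem{CMR} N.~Cancrini, F.~Martinelli and C.~Roberto, \emph{The logarithmic Sobolev constant of Kawasaki dynamics under a mixing condition revisited}, Ann. Inst. H. Poincar\'e Probab. Statist. 38 (2002).

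\bibitem{CY} C.-C.~Chang and H.-T.~Yau, \emph{Fluctuations of one-dimensional Ginzburg--Landau models in nonequilibrium}, Comm. Math. Phys. 145 (1992).

\bibitem{DP} A.~De~Masi and E.~Presutti, \emph{Mathematical Methods for Hydrodynamic Limits}, Lecture Notes in Math. 1501, Springer, 1991.

\bibitem{EK} S.~N.~Ethier and T.~G.~Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{FPV} P.~A.~Ferrari, E.~Presutti and M.~E.~Vares, \emph{Non equilibrium fluctuations for a zero range process}, Ann. Inst. H. Poincar\'e Probab. Statist. 24 (1988).

\bibitem{Friedman} A.~Friedman, \emph{Partial Differential Equations of Parabolic Type}, Prentice-Hall, 1964.

\bibitem{Fritz} J.~Fritz, \emph{On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo--Papanicolau--Varadhan}, Comm. Math. Phys. 133 (1990).

\bibitem{GGM} A.~Giunti, C.~Gu and J.-C.~Mourrat, \emph{Quantitative homogenization of interacting particle systems}, Ann. Probab. 50 (2022).

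\bibitem{GJ} P.~Gon\c calves and M.~Jara, \emph{Nonlinear fluctuations of weakly asymmetric interacting particle systems}, Arch. Ration. Mech. Anal. 212 (2014).

\bibitem{JLQY} E.~Janvresse, C.~Landim, J.~Quastel and H.-T.~Yau, \emph{Relaxation to equilibrium of conservative dynamics. I: Zero-range processes}, Ann. Probab. 27 (1999).

\bibitem{JM} M.~Jara and O.~Menezes, \emph{Non-equilibrium fluctuations of interacting particle systems}, arXiv:1810.09526.

\bibitem{KL} C.~Kipnis and C.~Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{LSU} O.~A.~Lady\v zenskaja, V.~A.~Solonnikov and N.~N.~Ural'ceva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{LaSe} C.~Landim and S.~Sethuraman, \emph{Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$}, arXiv:2609.37897.

\bibitem{LuSt} E.~Lu\c con and W.~Stannat, \emph{Transition from Gaussian to non-Gaussian fluctuations for mean-field diffusions in spatial interaction}, Ann. Appl. Probab. 26 (2016).

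\bibitem{Spohn} H.~Spohn, \emph{Large Scale Dynamics of Interacting Particles}, Springer, 1991.

\bibitem{Yau} H.-T.~Yau, \emph{Logarithmic Sobolev inequality for generalized simple exclusion processes}, Probab. Theory Related Fields 109 (1997).

\end{thebibliography}

\end{document}
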